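\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\val}{\mathsf{val}}
\newcommand{\agg}{\mathsf{agg}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calG}{\mathcal{G}}

\title{Stochastic Games, Treewidth and Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that simple stochastic games, mean-payoff games and, more generally, turn-based stochastic games with discounted or mean payoff can be solved in deterministic polynomial time on graphs of bounded treewidth, with all numbers written in binary. The algorithm keeps for each player the set of certificates that have not been refuted yet, and repeatedly refutes a noticeable fraction of one of the two sets. For this it has to count the surviving certificates. We do so by compiling them into a structured d-DNNF, in a way that resembles the shape construction that Capelli and Mengel introduced for quantified formulas. Applying the algorithm recursively, we also show that parity games are fixed-parameter tractable in the treewidth $k$: for every fixed $\varepsilon>0$, the winner can be found in time $2^{O(k^4\log k)}n^{2+\varepsilon}$.
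\end{abstract}

\section{Introduction}

Many graph problems become easy when the graph is close to a tree, and games of infinite duration are a long-studied test case. For example, Obdr\v{z}\'alek~\cite{Obd03} solved parity games of treewidth $k$ in time $n^{O(k^2)}$, which Fearnley and Schewe~\cite{FS13} lowered to $n^{O(k)}$. These dynamic programs do not extend to mean-payoff and discounted games~\cite{ZP96} or to simple stochastic games~\cite{Con92}. There, a subgame seen from a separator is a piecewise linear function with no evident small description. The best bound in terms of treewidth that we know of is due to Chatterjee, Meggendorfer, Saona and Svoboda~\cite{CMSS23}. They solve a simple stochastic game $G$ in time $|G|^{O(k\log n)}$, which is quasi-polynomial even for constant~$k$. To our knowledge, two questions have thus remained open. Can the quantitative games be solved in polynomial time for every fixed $k$? And are parity games fixed-parameter tractable in $k$ (see~\cite{GLMMO15} for their parameterized complexity)?

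In this paper, we answer both questions positively. Our counting step resembles a construction of Capelli and Mengel~\cite{CM18}. They project and negate a structured DNNF by grouping partial assignments by their \emph{shape}. The resulting circuit is deterministic, so its models can be counted, and its width is the number of shapes, however large the input is. What we compile is the record of a search. Each player has an exponentially large set of possible certificates, and the algorithm keeps a list of local reasons for which certificates are wrong. The survivors are the certificates for which no reason on the list applies. They turn out to have only polynomially many shapes, so we can count them. Counting lets us find a local question that is bad for one of the players, whatever its answer. Figure~\ref{fig:scheme} shows the resulting loop.

\begin{figure}[ht]
\centering
\fbox{\parbox{3.1cm}{\centering Lists of refuted boxes for both players}}
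$\to$
\fbox{\parbox{3.1cm}{\centering d-DNNF counting the surviving certificates}}
$\to$
\fbox{\parbox{3.1cm}{\centering Local question adding a large box to one list}}
\caption{One round. We stop when one player has no certificate left.}
\label{fig:scheme}
\end{figure}

For instance, we compute the exact values and optimal strategies of a stochastic game $G$ of treewidth $k$ in time $2^{O(k^3\log k)}|G|^{O(k)}$. For parity games, the local questions can be made to concern whole subgames and be answered recursively. This gives a nearly quadratic running time for every fixed treewidth, and also for every fixed cliquewidth when an expression is given.

Two other ingredients have clear predecessors. Chen, Li and Yannakakis~\cite{CLY24} find fixed points of $\ell_\infty$-contractions with polynomially many queries. They also shrink a set of candidates by looking at the coordinate in which two points differ most, but they do not compute their queries in polynomial time. Playing two families of certificates against each other is a classical argument in communication complexity~\cite{AUY83}. What we add is a way to localize these arguments on a tree, so that everything they learn can be compiled.

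We proceed as follows. Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:warmup} explains the idea on a path and proves a lemma on comparisons. Section~\ref{sec:main} gives the general algorithm. Sections~\ref{sec:stoch} and~\ref{sec:parity} apply it to stochastic games and to parity games, and Section~\ref{sec:limits} discusses its limits.

\section{Preliminaries}
\label{sec:prelim}

Logarithms are binary. We use that $(\log n)^s\le 2^{O(s\log s)}n^{\varepsilon}$ for $s\ge2$ and fixed $\varepsilon>0$, which follows from $\ln n\le (s/\varepsilon)n^{\varepsilon/s}$.

\paragraph{Stochastic games.} A \emph{stochastic game} $G$ is a finite directed graph without parallel edges in which every vertex has a successor and belongs to Max, to Min or to chance. The edges leaving a chance vertex have positive rational probabilities that sum to $1$. Every edge $vu$ has a rational reward $r_{vu}$, which after rescaling lies in $[0,1]$. A token is moved along the edges by the owner of its current vertex. A play with rewards $r_0,r_1,\dots$ has \emph{discounted payoff} $(1-\gamma)\sum_i\gamma^ir_i$, for a given rational $0<\gamma<1$, and \emph{mean payoff} $\liminf_j\frac1j\sum_{i<j}r_i$. Max maximizes the expected payoff and Min minimizes it.

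We write $n$ for the number of vertices and $|G|$ for the length of the binary encoding, including $\gamma$. To \emph{solve} $G$ is to compute the values of all vertices and optimal positional strategies. \emph{Mean-payoff games} are the case without chance. \emph{Simple stochastic games} are the case of mean payoff in which the loop at an absorbing target has reward $1$ and all other rewards are $0$. Let $\op_v$ be the maximum, the minimum or the expectation, according to the owner of $v$.

\begin{proposition}\label{prop:known}
\begin{enumerate}
\item[(a)] {\rm\cite{Sha53}} The discounted values are the unique solution of the equations $z_v=\op_v\big((1-\gamma)r_{vu}+\gamma z_u : vu \text{ an edge}\big)$. Choosing edges that attain the maxima and minima gives optimal positional strategies.
\item[(b)] {\rm\cite{AM09}} There is a polynomial $p$ such that positional strategies that are optimal for the discount factor $1-2^{-p(|G|)}$ are optimal for the mean payoff.
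\end{enumerate}
\end{proposition}

\paragraph{Treewidth.} The treewidth of a game is that of its underlying undirected graph, and $k\ge2$ always denotes an upper bound on it. All trees are rooted and have at most two children per node, and $T_t$ is the subtree of $T$ rooted in $t$. In time $2^{O(k)}n$ one can compute such a tree decomposition $(T,(B_t)_t)$ with $O(n)$ nodes, bags of size $O(k)$ and height $O(\log n)$~\cite{Kor21,BH98}.

\paragraph{Circuits.} A conjunction is \emph{decomposable} if its inputs share no variable, and a disjunction is \emph{deterministic} if its inputs share no model. In a DNNF all conjunctions are decomposable, and in a d-DNNF all disjunctions are moreover deterministic. The circuit is \emph{structured} if its conjunctions split the variables along a fixed tree. Its \emph{width} is the largest number of disjunctions at a node of that tree. Capelli and Mengel~\cite{CM18} turn a complete structured DNNF $D$ of width $w$ into a d-DNNF of width at most $2^w$ for $\neg\exists Z\,D$, with one gate per shape. We spell out a similar construction for the case that we need.

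\section{Warm-up: Disagreement on a path}
\label{sec:warmup}

Consider a computation $z_t=f_t(z_{t+1})$, for $t=N-1,\dots,1$, with nondecreasing functions $f_t$. One player claims that $z_1$ is large and offers numbers that should satisfy $x_N\le z_N$ and $x_t\le f_t(x_{t+1})$. The other claims that it is small and offers numbers $y_t$ that should satisfy the opposite inequalities. If $x_1>y_1$ and $x_N\le y_N$, there is a $t$ with $x_t>y_t$ and $x_{t+1}\le y_{t+1}$, and one of the players has cheated at $t$.

This argument only compares numbers, so it handles many offers at once. Suppose that $x_t>p\ge y_t$ and $x_{t+1}\le q\le y_{t+1}$ for all $x$ in a set $A$ and all $y$ in a set $B$. If $f_t(q)\le p$, all of $A$ is refuted, and otherwise all of $B$ is. We now show that such sets can be chosen large on both sides. The tool is the dyadic decomposition familiar from range searching~\cite{Ben80}; see~\cite{BCSTT21} for related bounds on bicliques.

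Let $I,J\in\{0,\dots,2^\lambda-1\}^m$, with entries written as $\lambda$-bit strings, most significant bit first. The \emph{pattern} of $(I,J)$ records for each coordinate either that the two entries are equal, or the first position in which they differ and which entry is larger. A \emph{tile} is the set of all pairs with a given pattern and, in each coordinate, a given longest common prefix. Every tile has the form $A\times B$, where $A$ and $B$ are products of intervals. Different tiles with the same pattern have disjoint sets $A$ and disjoint sets $B$.

\begin{lemma}\label{lem:tile}
Let $I$ and $J$ be independent random vectors. Every family of tiles that contains $(I,J)$ with probability at least $p>0$ has a tile $A\times B$ for which both $\Pr[I\in A]$ and $\Pr[J\in B]$ are at least $p/(2(2\lambda+1)^m)$.
\end{lemma}
\begin{proof}
There are $(2\lambda+1)^m$ patterns. So for one of them, the tiles $A_i\times B_i$ of the family with this pattern have total probability at least $p'=p/(2\lambda+1)^m$. Let $a_i=\Pr[I\in A_i]$ and $b_i=\Pr[J\in B_i]$. By disjointness, $\sum a_i\le1$ and $\sum b_i\le 1$. Hence
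\[p'\le\sum_ia_ib_i\le\sum_i\min(a_i,b_i)(a_i+b_i)\le2\max_i\min(a_i,b_i).\qedhere\]
\end{proof}

\section{Opposed systems on a tree}
\label{sec:main}

\subsection{Definitions}

\paragraph{Zones and boxes.} Fix a tree $T$ with $N$ nodes and positive integers $L$ and $c\le m\le c^2$. Every node $t$ has a dimension $1\le c_t\le c$ and a set $\Phi_t$ of at most $m$ linear \emph{forms} on $\mathbb Z^{c_t}$. This set contains all coordinates $z(i)$, and its other elements are differences $z(i)-z(j)$. A \emph{zone} at $t$ is the set of integer points of $[-2^L,2^L]^{c_t}$ that satisfy given lower and upper bounds on the forms in $\Phi_t$. The \emph{scope} of $t$ consists of $t$ and its children. A \emph{box} at $t$ is a product of zones, one at each node in the scope of $t$.

\paragraph{Systems.} A \emph{system} $\calX$ gives every node $t$ a zone $D_t$, its \emph{domain}, and a subset $X_t$ of the product of the domains in its scope. An \emph{assignment} $x$ picks a point $x_t\in D_t$ for every $t$. We say that $x$ lies in $X_t$, or in a box at $t$, if its restriction to the scope of $t$ does. A \emph{solution} is an assignment that lies in every $X_t$. We always consider two systems $\calX$ and $\calY$ with the same tree and forms. Their domains may differ.

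\paragraph{Conflicts.} An \emph{orientation} is a polynomial-time rule that says whether a pair $(x_t,y_t)$ points \emph{down} or \emph{up}. It may depend only on $t$ and on the signs of $\varphi(x_t)-\varphi(y_t)$ for $\varphi\in\Phi_t$. At the root, every pair points down. A node $t$ is a \emph{sink} for $(x,y)$ if the pair points down at $t$ and up at all children of $t$. This depends only on the scope of $t$. Every pair of assignments has a sink: start at the root and move to a child that points down as long as there is one.

The systems are \emph{opposed} if no node $t$ is a sink for a pair in $X_t\times Y_t$. In that case at most one of them has a solution. A \emph{conflict} at $t$ is a pair $(A,B)$ of nonempty boxes at $t$, within the domains of $\calX$ and $\calY$ respectively, such that $t$ is a sink for all pairs in $A\times B$. For opposed systems, we then have
\[A\cap X_t=\emptyset\qquad\text{or}\qquad B\cap Y_t=\emptyset.\]
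A \emph{referee} is a procedure that, given a conflict, returns one of these two statements that is true.

\subsection{Refuting one of two opposed systems}

The following theorem is the engine of all our results. Its algorithm accesses the sets $X_t$ and $Y_t$ only through the referee.

\begin{theorem}\label{thm:main}
Let $\lambda=\lceil\log(4Nm+1)\rceil$ and $Q=8N^2c(L+2)(2\lambda+1)^{3m}$. There is a deterministic algorithm that, given the tree, forms, domains, orientation and a referee of two opposed systems, names one of them that has no solution. It calls the referee at most $Q$ times and otherwise takes time $Q^{O(c)}$.
\end{theorem}

The proof takes up the rest of this section. We first count the points of a single zone. This is an elementary case of lattice point counting in fixed dimension~\cite{Bar94}.

\begin{observation}\label{obs:zone}
The size of a zone can be computed in time $(2c)^{O(c)}L^{O(1)}$.
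\end{observation}
\begin{proof}
More generally, we sum a polynomial over a bounded set given by difference constraints, starting with the polynomial $1$. Put $z(0)=0$. The last variable ranges from a maximum of terms $z(j)+a_j$ to a minimum of terms $z(j)+b_j$. Branch on the first index attaining the maximum and on the first attaining the minimum, and require that the range be nonempty. These conditions are difference constraints on the other variables. In each branch, Faulhaber's formula turns the sum over the last variable into a polynomial whose degree is larger by at most one. In total there are at most $c^{2c}$ branches, and the polynomials have at most $4^c$ monomials with coefficients of $(cL)^{O(1)}$ bits.
\end{proof}

\paragraph{Shapes.} Consider one system and a list $A_1,\dots,A_g$ of boxes at arbitrary nodes. An assignment \emph{survives} if it satisfies $\neg\exists i\,(x\in A_i)$. Under the negation stands a structured DNNF of width $O(g)$ whose inputs test membership in zones. The general bound of~\cite{CM18} thus gives width $2^{O(g)}$, but here few shapes occur.

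\begin{lemma}\label{lem:count}
The number of survivors, and the number of survivors in any further box, can be computed in time $(N+g+L+c)^{O(c)}$.
\end{lemma}
\begin{proof}
The \emph{shape} of a point $z\in D_t$ is the set of indices $i$ such that $A_i$ is a box at $t$ or at its parent and the zone of $A_i$ at $t$ contains $z$. These zones are delimited by at most $2mg$ hyperplanes $\varphi=a+\frac12$ with $\varphi\in\Phi_t$ and $a\in\mathbb Z$. The hyperplanes cut $D_t$ into at most $(2mg+1)^c$ nonempty cells. Each cell is a zone on which the shape is constant. We list the cells by inserting the hyperplanes one at a time and discarding empty cells with Observation~\ref{obs:zone}. This gives all shapes $S$ at $t$, and for each the size of the set $P_t(S)$ of points of shape $S$.

We build a gate $v_t(S)$ that accepts the assignments to $T_t$ in which $x_t$ has shape $S$ and which lie in no listed box at a node of $T_t$. If $t$ has children $t_1,t_2$, let
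\[v_t(S)=[x_t\in P_t(S)]\wedge\bigvee_{S_1,S_2}v_{t_1}(S_1)\wedge v_{t_2}(S_2),\]
where $S_1,S_2$ range over the shapes for which $S\cap S_1\cap S_2$ contains no index of a box at $t$. With fewer children, omit the missing ones. The gates are correct by induction. The conjunctions are decomposable, and the disjunctions are deterministic because a point has only one shape. So we count models by replacing $\wedge$ by multiplication, $\vee$ by addition and the inputs by $|P_t(S)|$. Summing over the shapes at the root gives the number of survivors. All numbers have $O(NcL)$ bits.

For the second claim, add the further box to the list and subtract the two counts.
\end{proof}

\paragraph{Finding a large conflict.} Let $\delta=1/(4N(2\lambda+1)^{3m})$. It is essential that $\delta$ does not depend on the length of the lists.

\begin{lemma}\label{lem:conflict}
Suppose that each system has a list of at most $Q$ boxes and at least one survivor. In time $Q^{O(c)}$ we can find a conflict $(A,B)$ such that $A$ contains at least a $\delta$-fraction of the survivors of $\calX$, and $B$ at least a $\delta$-fraction of those of $\calY$.
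\end{lemma}
\begin{proof}
Let $x$ and $y$ be independent, uniformly random survivors, and let $\eta=1/(2Nm)$. For every $t$ and $\varphi\in\Phi_t$, partition the integers of $[-2^{L+1},2^{L+1}]$ into intervals from left to right. Each time, take the longest interval that contains $\varphi(x_t)$ with probability at most $\eta$, or a single integer if there is no such interval. Two consecutive intervals together have probability more than $\eta$. So there are at most $4Nm+1$ intervals, and we number them in order with $\lambda$ bits. They are found by binary search with Lemma~\ref{lem:count}.

Call $(x,y)$ \emph{ambiguous} if, for some $t$ and $\varphi$, the numbers $\varphi(x_t)$ and $\varphi(y_t)$ lie in the same interval and this interval is not a singleton. For every fixed $y$, this has probability at most $Nm\eta=1/2$.

For a node $t$, let $I_t$ be the vector of the interval numbers of $\varphi(x_s)$, for $s$ in the scope of $t$ and $\varphi\in\Phi_s$. Define $J_t$ in the same way from $y$. These vectors have at most $3m$ coordinates. Call a tile at $t$ \emph{good} if every coordinate in which its pattern records equality names a singleton interval, and the signs given by its pattern make $t$ a sink. If $(x,y)$ is not ambiguous and $t$ is a sink for it, then $(I_t,J_t)$ lies in a good tile. Since every pair has a sink, there is a $t$ for which this happens with probability at least $1/(2N)$. By Lemma~\ref{lem:tile}, some good tile has probability at least $\delta$ on both sides.

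A range of interval numbers corresponds to a range of values of a form. So the two sides of this tile, intersected with the domains, are boxes $A$ and $B$. As the tile is good, all pairs in $A\times B$ have the signs given by its pattern, and $(A,B)$ is a conflict.

To find such a tile, note that the interval boundaries cut every domain into $(2Nc)^{O(c)}$ cells. A node $t$, a pattern, and a cell at each node in the scope of $t$ determine at most one tile whose first side contains these cells. We try all these choices and compute both probabilities with Lemma~\ref{lem:count}.
\end{proof}

\paragraph{The algorithm.} Start with two empty lists. While both systems have survivors, find a conflict $(A,B)$ with Lemma~\ref{lem:conflict} and call the referee. If it answers $A\cap X_t=\emptyset$, add $A$ to the list of $\calX$. Otherwise add $B$ to the list of $\calY$. When a system has no survivor, name it.

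Solutions always survive, so the answer is correct. The product of the two numbers of survivors is initially at most $2^{2Nc(L+2)}=2^{\delta Q}$. Every round multiplies it by at most $1-\delta<2^{-\delta}$. Being an integer, it is $0$ after at most $Q$ rounds. This proves Theorem~\ref{thm:main}.

\section{Algorithms for stochastic games}
\label{sec:stoch}

We now encode the statements that a value is large and that it is small as opposed systems. This removes the factor $\log n$ from the exponent in~\cite{CMSS23}.

\begin{theorem}\label{thm:stoch}
There is a deterministic algorithm that, given a stochastic game $G$ of treewidth $k$ with discounted or mean payoff, solves $G$ in time $2^{O(k^3\log k)}|G|^{O(k)}$.
\end{theorem}

We first compute the discounted value $z_{v_0}$ of one vertex $v_0$. Take a tree decomposition as in Section~\ref{sec:prelim}, with $N$ nodes, and add $v_0$ to all bags. Assign every edge to one node whose bag contains both its ends. Let $E_t(v)$ be the set of edges leaving $v$ that are assigned to nodes of $T_t$. Let $M$ be a positive integer, to be chosen later, by which we scale all values.

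\paragraph{Wires.} The coordinates at $t$ are called \emph{wires}. For every $v\in B_t$ there is a wire $\val_t(v)$ and, if $E_t(v)\ne\emptyset$, a wire $\agg_t(v)$. Every wire $j$ has a defining function $F_j$ and is \emph{controlled} by one node.
\begin{itemize}
\item The wire $\agg_t(v)$ is controlled by $t$. Its function applies $\op_v$ to the existing wires $\agg_s(v)$ at children $s$ of $t$ and to the terms $M(1-\gamma)r_{vu}+\gamma\,\val_t(u)$ for the edges $vu$ assigned to $t$. For a chance vertex we take the convex combination that weights each argument in proportion to the probability of $E_s(v)$ or of $vu$, respectively.
\item The wire $\val_t(v)$ is controlled by the parent $t'$ of $t$, or by $t$ if $t$ is the root. Its function is $\val_{t'}(v)$ if $t'$ exists and $v\in B_{t'}$. Otherwise $E_t(v)$ contains all edges leaving $v$, and the function is $\agg_t(v)$.
\end{itemize}
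Every $F_j$ reads only wires in the scope of the node that controls $j$. Moreover, for $h\ge0$,
\begin{equation}\label{eq:nonexp}
x_i\le y_i+h\text{ for all wires $i$ read by $F_j$}\quad\Longrightarrow\quad F_j(x)\le F_j(y)+h.
\end{equation}
By Proposition~\ref{prop:known}(a), the equations $z^*_j=F_j(z^*)$ have a solution with entries in $[0,M]$. It gives $\val_t(v)$ the number $Mz_v$, and $\agg_t(v)$ the maximum, minimum or conditional expectation of $M((1-\gamma)r_{vu}+\gamma z_u)$ over $vu\in E_t(v)$.

\paragraph{The two systems.} Let $R=\lceil4N/(1-\gamma)\rceil$, $R'=R+4N$ and $L=\lceil\log(M+R')\rceil$. Every wire ranges over the integers of $[-2^L,2^L]$. The forms at $t$ are its wires and their pairwise differences, so $c=O(k)$ and $m=O(k^2)$. Fix an integer $\theta$, and let $j_0$ be the wire $\val_t(v_0)$ at the root $t$.
\begin{itemize}
\item $X_t$ requires $x_j<F_j(x)$ for all wires $j$ controlled by $t$, and at the root also $x_{j_0}\ge\theta$.
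\item $Y_t$ requires $y_j>F_j(y)$ for all wires $j$ controlled by $t$, and at the root also $y_{j_0}\le\theta$.
\end{itemize}
Let $h_t$ be the maximum of $0$ and of the differences $x_j-y_j$ over the wires $j$ at $t$. At a node $t$ other than the root, the pair points down if $x_j-y_j=h_t$ for some wire $j$ at $t$ that is controlled by $t$. This depends only on the allowed signs, because $x_j-y_j\ge x_i-y_i$ is equivalent to $x_j-x_i\ge y_j-y_i$. Note that the orientation never compares wires at different nodes. This is why conflicts can be boxes.

\begin{lemma}\label{lem:opposed}
The systems $\calX$ and $\calY$ are opposed.
\end{lemma}
\begin{proof}
Suppose that $t$ is a sink for $(x,y)\in X_t\times Y_t$. Then $h_t$ is attained at a wire controlled by $t$. For the root, this holds because it controls all its wires and $x_{j_0}-y_{j_0}\ge0$. At a child $s$ the pair points up, so either $h_s=0\le h_t$, or $h_s$ is attained at a wire controlled by $t$. Hence the maximum $h$ of the numbers $h_s$ over the scope of $t$ equals $x_j-y_j$ for a wire $j$ controlled by $t$. By~\eqref{eq:nonexp},
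\[x_j<F_j(x)\le F_j(y)+h<y_j+h=x_j,\]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:solutions}
If $Mz_{v_0}\ge\theta+R'$, then $\calX$ has a solution. If $Mz_{v_0}\le\theta-R'$, then $\calY$ has a solution.
\end{lemma}
\begin{proof}
Give every wire a rank $\rho\in\{1,\dots,2N\}$. The rank of $\agg_t(v)$ is the postorder number of $t$, and that of $\val_t(v)$ is $N$ plus the preorder number of $t$. Whenever $F_j$ reads a wire $i$ without the factor $\gamma$, we have $\rho(i)<\rho(j)$. Put $e_j=R+2\rho(j)\le R'$ and $x_j=\lceil z_j^*\rceil-e_j$, which lies in the domain.

When we pass from $z^*$ to $x$, an undiscounted argument $i$ of $F_j$ decreases by at most $e_i\le e_j-2$. A discounted argument decreases by at most $\gamma R'\le R\le e_j-2$, by the choice of $R$. Thus $F_j(x)\ge z_j^*-e_j+2>x_j$. Also $x_{j_0}\ge Mz_{v_0}-R'\ge\theta$, so $x$ is a solution. The second claim follows in the same way with $y_j=\lfloor z^*_j\rfloor+e_j$.
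\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stoch}]
We first give a referee. It tests whether $A\cap X_t$ is empty. If it is not, then $B\cap Y_t$ is empty by Lemma~\ref{lem:opposed}. Each of the $O(k)$ conditions $x_j<F_j(x)$ is a conjunction or a disjunction of $O(k)$ linear inequalities. So the test amounts to $k^{O(k)}$ integer programs in $O(k)$ variables. Each is solved in time $k^{O(k)}$ times a polynomial in its length~\cite{Kan87}.

Now search for $z_{v_0}$, keeping integers $a<b$ with $a-R'\le Mz_{v_0}\le b+R'$. Start with $a=0$ and $b=M$. While $b>a+1$, run Theorem~\ref{thm:main} with $\theta=\lfloor(a+b)/2\rfloor$. If it names $\calX$, set $b=\theta$, and otherwise set $a=\theta$. Lemma~\ref{lem:solutions} shows that the invariant is preserved. At the end, $|z_{v_0}-a/M|\le(R'+1)/M$.

Under optimal positional strategies, the values solve a nonsingular linear system. By Cramer's rule, their denominators are at most a computable bound $K=2^{|G|^{O(1)}}$. We choose $M=4K^2(R'+1)$ and recover $z_{v_0}$ exactly from $a/M$ by continued fractions. Doing this for every $v_0$ gives all values, and Proposition~\ref{prop:known}(a) gives optimal strategies.

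We have $L=|G|^{O(1)}$ and $Q=|G|^{O(1)}(\log|G|)^{O(k^2)}$. There are $O(nL)$ runs of time $Q^{O(k)}$, so the total time is $|G|^{O(k)}(\log|G|)^{O(k^3)}\le2^{O(k^3\log k)}|G|^{O(k)}$.

For the mean payoff, solve the discounted game of Proposition~\ref{prop:known}(b), which has the same graph and polynomial size. The resulting strategies are optimal. The values are the long-run average rewards of the Markov chain that they induce, and these are computed by linear algebra.
\end{proof}

\begin{corollary}
For every fixed $k$, simple stochastic games, discounted games and mean-payoff games of treewidth at most $k$ can be solved in polynomial time.
\end{corollary}

\section{Algorithms for parity games}
\label{sec:parity}

In Theorem~\ref{thm:main}, the running time has the dimension in its exponent, but the number of calls to the referee is nearly quadratic in $N$. For parity games, certificates only need numbers with $O(\log n)$ bits. We can then apply the theorem to a very small tree whose leaves stand for large subgames.

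\begin{theorem}\label{thm:parity}
For every fixed $\varepsilon>0$ there is a deterministic algorithm that, given a parity game with $n$ vertices and treewidth $k$ and a vertex $v_0$, finds the winner from $v_0$ in time $2^{O(k^4\log k)}n^{2+\varepsilon}$.
\end{theorem}

\paragraph{Weights.} Let $a\oplus b$ be the later of $a$ and $b$ in the list $0,1,-1,2,-2,\dots$. This operation is nondecreasing in both arguments for the usual order of the integers, and $a\oplus b>0$ if and only if $a+b>0$. In a \emph{parity game}, vertices belong to Even or Odd and edges have integer weights in $[-d,d]$. The weight of a path is the $\oplus$ of the weights of its edges. Even wins an infinite play if the $\oplus$ of the weights seen infinitely often is positive, and a player who cannot move loses. The usual form is obtained by giving weight $(-1)^pp$ to the edges leaving a vertex of priority $p\ge1$. After renumbering, $d=n^{O(1)}$. From every vertex, one of the players has a positional winning strategy~\cite{EJ91}. Raising weights along a play that Even wins keeps it winning for her.

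\paragraph{Subgames.} Replace dead ends of the input by losing loops, and take the tree decomposition and the wires of Section~\ref{sec:stoch}. Turn the wires $\val_t(v)$ and $\agg_t(v)$ into vertices of the owner of $v$, with an edge from every wire to each wire that its function reads. An edge from $\agg_t(v)$ to $\val_t(u)$ gets the weight of $vu$, and all other edges get weight $0$. From $\val_t(v)$, the owner of $v$ picks an arbitrary edge $vu$ in finitely many moves and arrives at a wire $\val_s(u)$. So the new game is equivalent to the old one. Its vertices are partitioned into the sets $V_t$ of wires at $t$, of size $O(k)$. Every edge stays in one such set or joins the sets of a node and its parent.

The \emph{exits} of $t$ are the vertices in the set of its parent; the root has none. For $a\in V_t$ and integers $q_b\in[-d,d+1]$ indexed by the exits, the game $\calG(t,a,q)$ starts in $a$ and stops when it reaches an exit $b$. Even then wins if the path has weight at least $q_b$. Plays that reach no exit are judged as usual. Describing subgames by such thresholds follows~\cite{Obd03,FS13}. Our task is a game of this form at the root.

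\begin{observation}\label{obs:positional}
One of the players wins $\calG(t,a,q)$ with a positional strategy.
\end{observation}
\begin{proof}
Let the only edge leaving an exit $b$ go to $a$ and have weight $1-q_b$. Take a positional winning strategy from $a$ in this parity game. A path of weight $\omega$ from $a$ to $b$ that follows the strategy can be repeated forever, and $\omega\oplus(1-q_b)>0$ if and only if $\omega\ge q_b$. So the strategy also wins $\calG(t,a,q)$.
\end{proof}

\paragraph{The two systems.} We solve $\calG(t,a_0,q)$ as follows, for an integer $\beta\ge2$ chosen later. A node $s$ of $T_t$ is \emph{large} if $|T_s|>|T_t|/\beta$, and \emph{small} otherwise. The large nodes form a tree with root $t$, fewer than $\beta$ leaves and height $O(\log n)$. Let $T^*$ consist of the large nodes and their children. It has $O(\beta\log n)$ nodes, and its small nodes are leaves.

At a node $s$ of $T^*$ there is a coordinate $ab$ for every $a\in V_s$ and every exit $b$ of $s$. Its domains are $x_{ab}\in[-d,d+1]$ and $y_{ab}\in[-d-1,d]$. For every $a\in V_s$ there is also a coordinate $a*$ with domain $\{0,1\}$. The only forms are the coordinates. Even \emph{claims} $a$ if $x_{a*}=1$, and her claim is that she wins $\calG(s,a,(x_{ab})_b)$. Odd claims $a$ if $y_{a*}=0$, and his claim is that he wins $\calG(s,a,(y_{ab}+1)_b)$. At $s\ne t$, a pair points down if
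\begin{equation}\label{eq:down}
\text{for some $a\in V_s$, we have $y_{a*}<x_{a*}$ and $y_{ab}<x_{ab}$ for all exits $b$.}
\end{equation}

For small $s$, the sets $X_s$ and $Y_s$ require that all claims of the player at $s$ be true. For large $s$, the set $X_s$ requires that Even's claims at $s$ be true in a modified graph $H_s(x)$. In it, every vertex $a'$ in the set of a child of $s$ is replaced as follows. If Even does not claim $a'$, it becomes a dead end of Even. Otherwise it becomes a vertex of Odd whose edges go, with weight $x_{a'b}$, to all $b\in V_s$ with $x_{a'b}\le d$. We define $Y_s$ and $H_s(y)$ in the same way, exchanging the players and using the edges with $y_{a'b}\ge-d$. At $t$ we require in addition that $a_0$ be claimed, with $x_{a_0b}\ge q_b$ for all $b$ in $X_t$, and $y_{a_0b}<q_b$ for all $b$ in $Y_t$.

\begin{lemma}\label{lem:paritysystems}
These systems are opposed, and the system of the winner of $\calG(t,a_0,q)$ has a solution.
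\end{lemma}
\begin{proof}
Suppose that $s$ is a sink for $(x,y)\in X_s\times Y_s$. Then~\eqref{eq:down} holds for some $a$; for $s=t$, take $a=a_0$. Both players claim $a$. If $s$ is small, playing their strategies against each other gives a contradiction.

Let $s$ be large. The pair points up at the children. So for every vertex $a'$ of a child that both players claim, there is $b(a')\in V_s$ with $-d\le x_{a'b(a')}\le y_{a'b(a')}\le d$. The edge from $a'$ to $b(a')$ thus exists in both $H_s(x)$ and $H_s(y)$. Play the two strategies against each other from $a$, always moving from $a'$ to $b(a')$. The play never meets a vertex of a child that some player does not claim, since that player would lose. We get one sequence of vertices that Even wins in $H_s(x)$ and Odd wins in $H_s(y)$. This is impossible, because in $H_s(y)$ its weights are no smaller and the thresholds are no larger.

Now suppose that Even wins $\calG(t,a_0,q)$, with a positional strategy $\sigma$. She claims exactly the vertices that occur on $\sigma$-plays of this game. For a claimed $a\in V_s$, let $x_{ab}$ be the least weight of a $\sigma$-path from $a$ that leaves the sets of $T_s$ for the first time at its end $b$. If there is no such path, or $a$ is not claimed, let $x_{ab}=d+1$. A $\sigma$-play from a claimed $a$ that reaches no exit of $s$ is a suffix of a winning play. So $\sigma$ makes all her claims true, and the additional condition at $t$ holds.

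For large $s$, she also plays $\sigma$ in $H_s(x)$. Replace every new edge by a fixed $\sigma$-path of the same weight. This turns each play into a $\sigma$-play, or a prefix of one, in the unmodified game. It preserves the weight of a finite play and the winner of an infinite one. In particular only claimed vertices are met before an exit, and a play that gets stuck at a vertex of a child is lost by Odd. So her claims hold in $H_s(x)$. The argument for Odd is the same, with greatest weights and $-d-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
By Lemma~\ref{lem:paritysystems}, Theorem~\ref{thm:main} names the loser of $\calG(t,a_0,q)$. It remains to give a referee and to bound the time. Let $(A,B)$ be a conflict at $s$. Here boxes are products of intervals.

If $s$ is large, we test whether $A\cap X_s$ is empty. For $s=t$, we first intersect $A$ with the box given by the additional condition. Even's claims stay true in $H_s(x)$ when we raise coordinates at the children or lower coordinates at $s$. So it suffices to test one corner of the box. This means solving $O(k)$ games with $O(k)$ reachable vertices. The proof of Observation~\ref{obs:positional} applies to them, so enumerating positional strategies takes time $k^{O(k)}(\log n)^{O(1)}$.

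If $s$ is small, let $x$ be the least point of $A$ and $y$ the greatest point of $B$. They satisfy~\eqref{eq:down} for some $a$. Solve $\calG(s,a,(x_{ab})_b)$ recursively. If Odd wins, then every point of $A$ makes a false claim about $a$. If Even wins, then every point of $B$ does.

We have $c=m=O(k^2)$, $L=O(\log n)$ and $|T^*|=O(\min(n,\beta\log n))$. Thus $Q\le\beta^2(\log n)^{\alpha k^2}$ for an absolute constant $\alpha$ and $n\ge4$. Choose $\beta=\lceil(\log n)^{\alpha k^2/\varepsilon}\rceil$, so that $Q\le\beta^{2+\varepsilon}$. Every call makes at most $\beta^{2+\varepsilon}$ recursive calls, on subtrees that are smaller by a factor of at least $\beta$. The total number of calls is therefore at most
\[\sum_{0\le i\le\log_\beta|T|}\beta^{(2+\varepsilon)i}=O(n^{2+\varepsilon}).\]
With subtree sizes precomputed, the work of one call is $\beta^{O(k^2)}=(\log n)^{O(k^4)}\le2^{O(k^4\log k)}n^\varepsilon$. Starting with $\varepsilon/2$ in place of $\varepsilon$ gives the bound.
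\end{proof}

For cliquewidth, Obdr\v{z}\'alek~\cite{Obd07} gave an algorithm whose exponent depends on the width. This dependence can be removed too.

\begin{corollary}
For every fixed $\varepsilon>0$, given a parity game with priorities on its vertices and a directed $k$-expression with $\ell$ operations for its graph, the winner from a vertex can be found in time $2^{O(k^4\log k)}\ell^{2+\varepsilon}$.
\end{corollary}
\begin{proof}
For every subexpression, label and player, create an \emph{up} vertex and a \emph{down} vertex owned by that player. Every up vertex leads to the player's up vertex for the label that it becomes in the parent expression. The down vertices are linked in the same way in the opposite direction. At an operation that adds edges from label $i$ to label $j$, each player's up vertex for $i$ leads to that player's down vertex for $j$. Replace the edges leaving an original vertex $v$ by one edge, with the weight of its priority, to its owner's up vertex for the leaf and label that create $v$. Both down vertices for this leaf and label lead to $v$. All other weights are $0$.

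From $v$, its owner can steer to exactly the original successors of $v$, so winners are preserved. The new game has $O(k\ell)$ vertices, and the expression tree gives a tree decomposition of width $O(k)$. Apply Theorem~\ref{thm:parity}.
\end{proof}

\section{Limits of the approach}
\label{sec:limits}

Theorem~\ref{thm:main} works with domains of exponential size. One may wonder whether the tree structure alone is responsible for this. It is not: the second system is needed.

\begin{observation}
Deciding whether a single system has a solution is NP-hard, even if $T$ is a path, $c=1$, and emptiness of $A\cap X_t$ can be tested in polynomial time for all boxes $A$.
\end{observation}
\begin{proof}
Encode an instance $a_1,\dots,a_N,b$ of Subset Sum by $x_1=b$, $x_{N+1}=0$ and $x_t-x_{t+1}\in\{0,a_t\}$.
\end{proof}

Our last corollary also has no counterpart for weights on edges, short of a polynomial algorithm for all mean-payoff games. Indeed, the equivalent energy games are as hard on bounded cliquewidth as in general~\cite{CHKN14}. Finally, the algorithm of Theorem~\ref{thm:stoch} is not strongly polynomial, and its exponent grows with $k$. The recursion of Section~\ref{sec:parity} does not remove this growth, because each level costs a factor $L$, which is then polynomial in $|G|$. We do not know whether mean-payoff games are fixed-parameter tractable in the treewidth.

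\end{document}
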